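\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\La{\Lambda}
\def\eps{\epsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Exp}{Exp}
\newcommand{\qb}[2]{\genfrac{\{}{\}}{0pt}{}{#1}{#2}}
\newcommand{\wy}[1]{\langle #1\rangle}

\begin{document}

\title{Fermionic Formula and the Shape of Kac Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coefficients of a Kac polynomial $A_d(q)$ are Betti numbers of
quiver varieties. Hausel and Rodriguez Villegas raised the problem of
finding the shape that such numbers take when the variety is large.
We prove that the shape is the Airy distribution, for every connected
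wild quiver and every regular direction in its imaginary cone.
We also determine the asymptotics of $A_d(1)$. The proof rests on the
$Q$-system of the quiver and on the equality of two fermionic forms,
which we establish for arbitrary quivers.
\end{abstract}

\maketitle

\section{Introduction}

Several generating series attached to a quiver are sums over partitions
in which two parts $j$ and $k$ interact through $\min(j,k)$.
Strings in the Bethe ansatz interact in the same way, so the methods
made for counting them can be tried on questions about quivers.

Let us begin with the quiver having one vertex and $g\ge2$ loops.
A representation of dimension $L$ over ${\mathbb F}_q$ is a $g$-tuple of
$L\times L$ matrices. The number of absolutely indecomposable ones, up to
isomorphism, is the {\bf Kac polynomial} $A_L(q)=\sum_i a_{L,i}q^i$ \cite{Ka}.
For $g=2$ one has
$$
A_1=q^2,\qquad A_2=q^5+q^3,\qquad A_3=q^{10}+q^8+q^7+q^6+q^5+q^4 .
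$$
For any quiver the coefficients are non-negative, and they are dimensions
of cohomology groups attached to quiver varieties \cite{CV,HLR}.

Hausel and Rodriguez Villegas \cite{HR} computed the Betti numbers of large
quiver varieties and related hyperk\"ahler manifolds. They saw much the same
skewed profile in different families, and raised the problem of finding its
limit. For the toric quiver varieties of complete graphs they identified
the limit with the {\bf Airy distribution}, the law of the area under a
Brownian excursion. Reineke \cite{Re} had found the same law for
non-commutative Hilbert schemes. In both cases the Poincar\'e polynomial
enumerates trees according to a statistic of area type. For Kac polynomials
there are asymptotic results when the dimension is fixed and the number of
arrows grows \cite{HeR,He}, and an exact formula for $A_L(1)$ in the example
above \cite{RV}. To our knowledge, the limit shape in growing dimension
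has not been determined for any fixed wild quiver.

The Bethe ansatz suggests a way in. For the $g$-loop quiver there is a
{\bf Fermionic formula}
$$
\sum_{\{m\}}\prod_{k\ge1}y^{km_k}\qb{p_k+m_k}{m_k}
=\Exp\Bigl(\sum_{L,i}a_{L,i}\,[L+2i-1]\,y^L\Bigr),
$$
$$
p_k=k+(2g-2)\sum_{j\ge1}\min(k,j)m_j ,
$$
where the brackets are symmetric $q$-numbers and $q$-binomial coefficients,
and $\Exp$ is the plethystic exponential. A large $q$-binomial coefficient
has a Gaussian profile. We shall see that taking the logarithm turns this
profile into the Airy distribution.

At a vertex without loops the vacancy numbers $p_k$ can be negative, and the
left side becomes an alternating sum. For Cartan matrices of finite type,
Hatayama, Kuniba, Okado, Takagi and Yamada \cite{HKOTY} studied two versions
of such a sum. The form $N$ keeps the terms with negative vacancy numbers and
the form $M$ discards them. Their key idea, which goes back to Kirillov for
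$A_n$, is that $N$ at $q=1$ is summed by a change of variables given by the
{\bf $Q$-system}, whose Jacobian is the Weyl denominator. They conjectured
$M=N$, and this was proved by Di Francesco and Kedem \cite{DK1,DK2}.
The link between fermionic forms and quiver varieties is due to
Lusztig \cite{Lu} and Mozgovoy \cite{Mo}.

Our purpose is to carry this idea to Cartan matrices of indefinite type.
The Jacobian then acquires a branch point, and the shape of the Kac
polynomials can be read off from it. The paper is arranged as follows.

In section 2 we fix notation and state the results that we quote.

In section 3 we define $N$ and $M$ for an arbitrary quiver, express $N$ by
Kac polynomials, and prove $M=N$ ({\sc Theorem} \ref{th:MN}).

In section 4 we sum $N$ at $q=1$ by the $Q$-system. To each direction of
growth we attach a critical solution of the $Q$-system, and show that it is
a square root branch point.

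In section 5 we state and prove the main result, {\sc Theorem} \ref{th:main}.
Let the quiver have $n$ vertices and let $d$ grow in a regular direction,
with total dimension $L$. Then $A_d(1)$ is asymptotic to an exponential times
$L^{-(n+4)/2}$. The degree of $A_d(q)$ is of order $L^2$, but its coefficients
are concentrated in degrees of order $L^{3/2}$, and on that scale they follow
the Airy distribution.

Three points about the proof should be stressed.
(i) No model by trees or paths is used.
(ii) The $Q$-system has a convexity which survives the signs in $N$, and this
is what produces the square root.
(iii) Both forms are needed: $N$ describes the singularity on the positive
axis, and $M$ shows that there is no other one.

Appendix \ref{app:ex} contains small examples of the identities in section 3.

\section{Kac polynomials}

\subsection{Preliminaries}
Fix a connected quiver with vertices $1,\ldots,n$. Loops and multiple arrows
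are allowed. For $a\ne b$ let $I_{ab}$ be the number of arrows between $a$ and
$b$, in either direction, and let $I_{aa}$ be twice the number of loops at $a$.
The Cartan matrix is $C_{ab}=2\delta_{ab}-I_{ab}$. For a vector $d$ we write
$|d|=\sum_a d_a$ and $y^d=\prod_a y_a^{d_a}$.

Put $H=\{(a,k)\mid 1\le a\le n,\ k\ge1\}$. In a formula containing
$\tau\in H$, the letters $a$ and $k$ stand for its two entries. Sequences
$x=(x_\tau)=(x^{(a)}_k)$ are multiplied and compared entrywise, and
$x\cdot x'=\sum_\tau x_\tau x'_\tau$. Set
\begin{equation}\label{eq:hat}
\hat x^{(a)}_k=\sum_{j\ge1}\min(k,j)x^{(a)}_j,\quad
(Gx)^{(a)}_k=\sum_b C_{ab}\hat x^{(b)}_k,\quad
(\wt x)_a=\sum_{k\ge1}kx^{(a)}_k .
\end{equation}
The matrix $G$ is symmetric, $\hat x^{(a)}_0=0$, and
\begin{equation}\label{eq:second}
2\hat x^{(a)}_k-\hat x^{(a)}_{k-1}-\hat x^{(a)}_{k+1}=x^{(a)}_k .
\end{equation}
A {\em configuration} is a finitely supported $m\in\Z_{\ge0}^H$, and its
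{\em size} is $|\wt m|$.

\subsection{Hua's formula}
For $d\in\Z_{\ge0}^n\setminus\{0\}$ let $A_d(q)=\sum_i a_{d,i}q^i$ be the Kac
polynomial of dimension vector $d$. Write $(q)_m=\prod_{i=1}^m(1-q^i)$. For a
series $B(y,q)$ without constant term in $y$, put
$\Exp B=\exp\sum_{e\ge1}B(y^e,q^e)/e$. We quote two results.

\begin{theorem}\label{th:known}
{\rm (1) \cite{HLR}} All $a_{d,i}$ are non-negative integers.

{\rm (2) \cite{Hu}} With the sum taken over all configurations,
$$
Z(y,q):=\sum_m\frac{q^{-\frac12m\cdot Gm}\,y^{\wt m}}{\prod_\tau(q^{-1})_{m_\tau}}
=\Exp\Bigl(\sum_d\frac{A_d(q)}{q-1}\,y^d\Bigr).
$$
\end{theorem}

\subsection{Airy distribution}
Let ${\mathcal B}$ be the area under the normalized Brownian excursion. It is
almost surely positive and has finite exponential moments. Its moments
are \cite{J}
\begin{equation}\label{eq:airy}
{\mathbb E}\,{\mathcal B}^r
=\frac{4\sqrt\pi\,2^{-r/2}\,r!}{\Gamma((3r-1)/2)}\,K_r,
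\end{equation}
where $K_0=-\frac12$ and
$K_r=\frac{3r-4}{4}K_{r-1}+\sum_{i=1}^{r-1}K_iK_{r-i}$.
We shall meet the $K_r$ in the following form, which is the classical
expansion of the product of the two Airy functions.

\begin{lemma}\label{lem:U}
The formal series
$$
U(x)=\sum_{j\ge0}U_jx^{-3j-\frac12}
:=\sum_{j\ge0}\frac{1}{12^jj!}\Bigl(-\frac{d}{dx}\Bigr)^{3j}x^{-\frac12}
$$
satisfies $-U'/U=4\sum_{r\ {\rm odd}}K_rx^{(1-3r)/2}$.
\end{lemma}

\begin{proof}
The recursion for $K_r$ says that both series
$R_\pm=\pm2\sum_r(\mp1)^rK_rx^{(1-3r)/2}$ solve $R'+R^2=x$.
Since $4K_1=\frac12$, there is a series $V\in x^{-1/2}(1+x^{-3}\Q[[x^{-3}]])$
with $V'/V=R_++R_-$. It is a product of two formal solutions of $w''=xw$,
hence $V'''=4xV'+2V$. This equation determines the coefficients of $V$
recursively, and it is satisfied by $U$.
\end{proof}

\section{Fermionic forms}

For $p\in\Z$ and $m\in\Z_{\ge0}$ we set
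$$
[p]=\frac{q^{p/2}-q^{-p/2}}{q^{1/2}-q^{-1/2}},\qquad
\qb{p+m}{m}=\prod_{i=1}^m\frac{[p+i]}{[i]} .
$$
For $p\ge0$ the latter is a Laurent polynomial in $q^{1/2}$ with non-negative
coefficients, invariant under $q\mapsto q^{-1}$. Fix an integer $\kappa\ge1$,
and define the vacancy numbers of a configuration $m$ by
\begin{equation}\label{eq:p}
p=\gamma-Gm,\qquad \gamma^{(a)}_k=\kappa k .
\end{equation}
Call $m$ {\em admissible} if $p\ge0$. The two fermionic forms are
$$
N_\kappa(y,q)=\sum_{m}y^{\wt m}\prod_\tau\qb{p_\tau+m_\tau}{m_\tau},\qquad
M_\kappa(y,q)=\sum_{m\ {\rm admissible}}y^{\wt m}\prod_\tau\qb{p_\tau+m_\tau}{m_\tau}.
$$
The choice of $\gamma$ ensures that every configuration has $p^{(a)}_k\ge0$ for
large $k$. For this reason no dominance condition will be needed.

The factorization in the next proof is the one used in \cite{Mo}.

\begin{proposition}\label{pr:exp}
We have $N_\kappa=\Exp B_\kappa$, where
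$$
B_\kappa(y,q)=\sum_{d,i}a_{d,i}\,[\kappa|d|+2i-1]\,y^d .
$$
\end{proposition}

\begin{proof}
The $q$-binomial theorem gives
$$
\qb{p+m}{m}=\sum_{i+j=m}\frac{q^{p(i-j)/2}}{(q^{-1})_i(q)_j}.
$$
Apply this to each factor of $N_\kappa$, so that $m=i+j$ is split into two
configurations. The exponent of $q$ becomes
$\frac12\gamma\cdot(i-j)-\frac12i\cdot Gi+\frac12j\cdot Gj$. Hence
$N_\kappa=Z(q^{\kappa/2}y,q)\,Z(q^{-\kappa/2}y,q^{-1})$.
Now use {\sc Theorem} \ref{th:known} (2).
\end{proof}

\begin{theorem}\label{th:MN}
For every quiver and every $\kappa\ge1$ we have $M_\kappa=N_\kappa$.
\end{theorem}

In \cite{DK1,DK2} the finite type analogue is deduced from the polynomiality
of solutions of the $Q$-system. We follow that argument, but apply it at one
vertex at a time. Only the $A_1$ system is then needed, in the following form.

\begin{lemma}\label{lem:vanish}
Fix $l\ge1$ and integers $p_l<0\le p_{l+1}$. For $1\le k\le l$ fix
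$\nu_k\in\Z_{\ge0}$ and $\sigma_k\in\{-\nu_k,-\nu_k+2,\ldots,\nu_k\}$.
Given $m_1,\ldots,m_l\in\Z_{\ge0}$, define $p_{l-1},\ldots,p_0$ by
$p_{k-1}-2p_k+p_{k+1}=2m_k-\nu_k$. Then
\begin{equation}\label{eq:vanish}
\sum_{m_1,\ldots,m_l\,:\ p_0=0}\ \prod_{k=1}^l
q^{\sigma_kp_k/4}\qb{p_k+m_k}{m_k}=0 .
\end{equation}
\end{lemma}

The sum is finite, since $p_0-2\sum_k km_k$ is constant.

\begin{proof}
Put $\zeta=q^{1/4}$. We work with formal Laurent series in $Q_1^{-1}$ whose
coefficients lie in $\Q(\zeta)[Q_0^{\pm1}]$, where $Q_0Q_1=\zeta^2Q_1Q_0$.
For $k\ge1$ define recursively
$$
\wy{i,j}_k=\zeta^{-ij}Q_{k-1}^iQ_k^j,\qquad
Q_{k+1}=\wy{-1,2}_k-\wy{-1,0}_k .
$$
By induction $Q_k$ is a unit of degree $k$ in $Q_1$, and
$Q_{k-1}Q_k=\zeta^2Q_kQ_{k-1}$. Thus
\begin{equation}\label{eq:weyl}
\wy{i,j}_k\wy{i',j'}_k=\zeta^{ij'-i'j}\wy{i+i',j+j'}_k .
\end{equation}
We also have $Q_{k-1}=\wy{2,-1}_{k+1}-\wy{0,-1}_{k+1}$, because both sides,
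multiplied on the right by $Q_{k+1}$, give $\zeta^2Q_k^2-1$. For $k=0$ we take
this formula as the definition of $Q_{-1}$.

Let ${\mathcal P}$ be the algebra generated by $Q_0^{\pm1}$, $Q_1$ and $Q_{-1}$.
Put $J_k=\wy{1,-1}_k+\wy{-1,1}_k-\wy{-1,-1}_k$. By (\ref{eq:weyl}),
$$
Q_kJ_k=\zeta^{-1}Q_{k-1}+\zeta Q_{k+1}\ \ (k\ge1),\qquad
Q_kJ_{k+1}=\zeta^{-1}Q_{k-1}+\zeta Q_{k+1}\ \ (k\ge0).
$$
So $J_k$ is independent of $k$ and lies in ${\mathcal P}$. The same relation
then shows that all $Q_k$ lie in ${\mathcal P}$.

Define a linear form by
${\mathcal L}(\sum c_{ij}\wy{i,j}_1)=\sum_ic_{i,-1}$.
The algebra ${\mathcal P}$ is spanned by the elements $Q_0^iQ_{\pm1}^j$ with
$j\ge0$. Among them only $Q_0^iQ_{-1}$ has a term in $Q_1^{-1}$, and
${\mathcal L}(Q_0^iQ_{-1})=\zeta^{-i}-\zeta^{-i}=0$.
Hence ${\mathcal L}({\mathcal P})=0$.

The two terms of $Q_{k+1}$ $q$-commute, so the $q$-binomial theorem gives
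$$
Q_{k+1}^{-p-1}=\sum_{m\ge0}\qb{p+m}{m}\wy{p+1,-2p-2-2m}_k\qquad(p\in\Z,\ k\ge1).
$$
Put $T_k(p,p')=\wy{p'+1,-p-1}_{k+1}$ and $\nu_k^\pm=(\nu_k\pm\sigma_k)/2\in\Z_{\ge0}$.
From the last formula and (\ref{eq:weyl}),
$$
Q_k^{\nu_k^-}\,T_k(p,p')\,Q_k^{\nu_k^+}
=\zeta^{\sigma_k(p+1)}\sum_{m\ge0}\qb{p+m}{m}T_{k-1}(2p-p'+2m-\nu_k,\,p).
$$
Apply this for $k=l,l-1,\ldots,1$, and note that
${\mathcal L}(T_0(p_0,p_1))=\delta_{p_0,0}$. We find that the left side of
(\ref{eq:vanish}) is a power of $\zeta$ times
$$
{\mathcal L}\bigl(Q_1^{\nu_1^-}\cdots Q_l^{\nu_l^-}\,T_l(p_l,p_{l+1})\,
Q_l^{\nu_l^+}\cdots Q_1^{\nu_1^+}\bigr).
$$
As $p_l<0\le p_{l+1}$, all exponents here are non-negative. The argument of
${\mathcal L}$ therefore lies in ${\mathcal P}$.
\end{proof}

\begin{proof}[Proof of {\sc Theorem} \ref{th:MN}]
For a non-admissible $m$ let $l$ be the largest index such that some
$p^{(a)}_l$ is negative, and let $a$ be the first such vertex. This vertex has
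no loop, since otherwise $p^{(a)}_l\ge0$. Consider the class of configurations
obtained from $m$ by changing $m^{(a)}_1,\ldots,m^{(a)}_l$ while keeping $\wt m$
fixed. The vacancy numbers with $k\ge l$ are constant on the class, and hence so
are $l$ and $a$. These classes partition the non-admissible configurations.
We show that each contributes zero to $N_\kappa$.

Write $p_k=p^{(a)}_k$, $m_k=m^{(a)}_k$ and $\nu_k=\sum_{b\ne a}I_{ab}m^{(b)}_k$.
By (\ref{eq:second}), the class is the range of summation in
(\ref{eq:vanish}). For $b\ne a$ the number $p^{(b)}_k+\frac12I_{ab}p_k$ is
constant on the class. The factor of $N_\kappa$ indexed by $(b,k)$ is a linear
combination, with constant coefficients, of the powers $q^{jp^{(b)}_k/2}$ with
$j=-m^{(b)}_k,-m^{(b)}_k+2,\ldots,m^{(b)}_k$. The product of these factors over
$b\ne a$ is thus a linear combination of the powers $q^{\sigma_kp_k/4}$ allowed
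in {\sc Lemma} \ref{lem:vanish}. The factors with $k>l$ are constant.
The lemma now applies.
\end{proof}

\section{$Q$-system}

\subsection{Lagrange inversion}
Introduce independent variables $\omega_\tau$ and consider the equations
\begin{equation}\label{eq:Q}
1-e^{-s_\tau}=\omega_\tau e^{-(Gs)_\tau}\qquad(\tau\in H).
\end{equation}
To a solution $s$ we attach $v=1-e^{-s}$ and $\La=e^s-1=v/(1-v)$.
Let $\omega(y)$ be the sequence $\omega^{(a)}_k=y_a^k$. For $\omega=\omega(y)$
and $Q^{(a)}_k=\exp\hat s^{(a)}_k$, equation (\ref{eq:Q}) becomes the $Q$-system
$$
(Q^{(a)}_k)^2=Q^{(a)}_{k+1}Q^{(a)}_{k-1}+y_a^k\prod_b(Q^{(b)}_k)^{I_{ab}},
\qquad Q^{(a)}_0=1 .
$$
There is a unique formal solution $s(\omega)$ without constant term.
The following formula is the change of variables of \cite[section 8]{HKOTY},
in the form given by Kuniba and Nakanishi \cite{KN}.

\begin{proposition}\label{pr:lagrange}
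With $p$ as in {\rm (\ref{eq:p})} and $s=s(\omega)$,
\begin{equation}\label{eq:Delta}
\Delta_\kappa(\omega):=\sum_m\prod_\tau\binom{p_\tau+m_\tau}{m_\tau}\omega_\tau^{m_\tau}
=\frac{\exp\sum_\tau(\kappa k+1)s_\tau}{\det(1+\La G)} .
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat finitely many $\omega_\tau$, the others being zero.
Equation (\ref{eq:Q}) reads $v_\tau=\omega_\tau\phi_\tau(v)$ with
$\phi_\tau=\prod_{\tau'}(1-v_{\tau'})^{G_{\tau\tau'}}$. Put
$f=\prod_\tau(1-v_\tau)^{-\gamma_\tau-1}$. The coefficient of $v^m$ in
$f\phi^m=\prod_\tau(1-v_\tau)^{-p_\tau-1}$ is the product of binomial
coefficients in (\ref{eq:Delta}). Good's formula \cite{Go} states that
$\sum_m\omega^m[v^m]f\phi^m
=f/\det(\delta_{\tau\tau'}-v_{\tau'}\partial\log\phi_\tau/\partial v_{\tau'})$.
This determinant is $\det(1+G\La)=\det(1+\La G)$.
\end{proof}

\subsection{Critical solution}
From now on we fix a direction $u\in\R^n$ with
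\begin{equation}\label{eq:u}
u_a>0,\qquad (Cu)_a<0\quad(1\le a\le n),\qquad |u|=1 .
\end{equation}

\begin{proposition}\label{pr:crit}
There are $\rho\in(0,1)^n$, a positive solution $\bar s$ of {\rm (\ref{eq:Q})}
at $\bar\omega=\omega(\rho)$, and positive sequences $\bar m,\bar p$ such that
\begin{equation}\label{eq:crit}
\bar p=-G\bar m,\qquad \bar m=\bar\La\bar p,\qquad \wt\bar m=u .
\end{equation}
Each of the sequences $\bar p$, $\bar m/\bar\omega$, $\bar s/\bar\omega$,
$\bar v/\bar\omega$, $\bar\La/\bar\omega$ lies between two positive constants.
\end{proposition}

\begin{proof}
The function $h(p,m)=(p+m)\log(p+m)-p\log p-m\log m$ is non-negative,
increasing and concave. In this proof $m$ is a real sequence and $p=-Gm$.
We maximize
$$
S(m)=\sum_\tau h(p_\tau,m_\tau)\quad\text{on}\quad
{\mathcal K}=\{m\mid m\ge0,\ p\ge0,\ \wt m\le u\}.
$$
The set ${\mathcal K}$ is convex and compact in the product topology, and the
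$p_\tau$ are continuous and uniformly bounded on it. We have
$h(p,m)\le-p\log(1-v)-m\log v$ for $0<v<1$. Taking $v=k^{-2}$ shows that the
series $S$ converges uniformly. So there is a maximizer $m$.

We first show that $m$ and $p$ are positive. Choose $\pi_k>0$ with
$\sum k\pi_k=1$. The point $m^0=(u_a\pi_k)$ lies in ${\mathcal K}$, and all
its $m^0_\tau$ and $p^0_\tau$ are positive by (\ref{eq:u}). If exactly one of
$p_\tau,m_\tau$ vanished, we would have
$S((1-t)m+tm^0)\ge(1-t)S(m)+ct\log(1/t)$ with $c>0$, which exceeds $S(m)$ for
small $t$. If both vanish, (\ref{eq:second}) gives
$p^{(a)}_{k-1}+p^{(a)}_{k+1}=-\sum_bI_{ab}m^{(b)}_k$, so all these terms
vanish. As the quiver is connected, the zeros spread over $H$ and $S(m)=0$.
This contradicts $S(m^0)>0$.

Put $s=\log(1+m/p)$ and $v=m/(p+m)$, so that $\partial h/\partial p=s$ and
$\partial h/\partial m=-\log v$. We next show that $\delta=u-\wt m$ is zero.
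Note that $p^{(a)}_k\to-(C\wt m)_a\ge0$ as $k\to\infty$. Suppose that
$\delta_a>0$ and $(C\wt m)_a<0$ for some $a$. Then $\inf_kp^{(a)}_k>0$, so
$\hat s^{(a)}_k$ is bounded and $v^{(a)}_k\to0$. We may increase $m^{(a)}_k$
slightly within ${\mathcal K}$. The derivative of $S$ in this direction is at
least $-\log v^{(a)}_k-2\hat s^{(a)}_k$, which is positive for large $k$.
This is impossible. Hence $(C\delta)_a=(Cu)_a<0$ whenever $\delta_a>0$, and
clearly $(C\delta)_a\le0$ whenever $\delta_a=0$. Adding $\delta_a$ to each
$m^{(a)}_1$ therefore decreases no $p_\tau$. It would increase $S$ unless
$\delta=0$.

Thus $\wt m=u$ and $\inf p>0$. All small finitely supported variations
preserving $\wt m$ are now allowed. So there are numbers $\eta_a$ with
$$
\partial S/\partial m_\tau=-\log v_\tau-(Gs)_\tau=k\eta_a .
$$
Since $Gs$ is bounded and $v_\tau\to0$, we have $\eta_a>0$.
Take $\rho_a=e^{-\eta_a}$, $\bar m=m$, $\bar p=p$ and $\bar s=s$.
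\end{proof}

We fix such a solution and put
\begin{equation}\label{eq:Sigma}
\Sigma=\sum_\tau\bar m_\tau\bar p_\tau(\bar m_\tau+\bar p_\tau).
\end{equation}

\subsection{Branch point}
Choose $R$ with $\max_a\rho_a<R<1$. Let $X$ be the Banach space of complex
sequences with norm $\sup_\tau|x_\tau|R^{-k}$. The map $G:X\to\ell^\infty$ is
compact. Hence (\ref{eq:Q}) is an analytic equation on $X\times X$. At a
solution, its linearization in $s$ is $(1-v)(1+\La G)$, with $\La G$ compact.

For $\La\in X$ the operator $\La G$ is of trace class on $\ell^2$ with weight
$R_1^{-k}$, $R<R_1<1$, and $1+\La G$ has the same kernel there as on $X$.
So the determinant in (\ref{eq:Delta}) is an analytic function of $s\in X$
(cf. \cite{Si}).

The linearization obeys a maximum principle. For positive $\La\in X$, call a
real $x\in X$ a {\em supersolution} if $(1+\La G)x\ge0$.

\begin{lemma}\label{lem:max}
Let $e\ne0$ be a supersolution with $\hat e\ge0$. Then $\inf_H\hat e>0$.
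If $(1+\La G)e=0$, the kernel of $1+\La G$ is $\C e$. Otherwise $1+\La G$ is
invertible, and every supersolution $x$ has $\hat x\ge0$.
\end{lemma}

\begin{proof}
The inequality for $e$ reads
$$
(2+2\La^{(a)}_k)\hat e^{(a)}_k\ge\hat e^{(a)}_{k-1}+\hat e^{(a)}_{k+1}
+\La^{(a)}_k\sum_bI_{ab}\hat e^{(b)}_k .
$$
So a zero of $\hat e$ would spread over $H$. If $\hat e^{(a)}_k\to0$, then
$$
\hat e^{(a)}_k=-\sum_{j>k}(j-k)e^{(a)}_j\le2\sum_{j>k}j\La^{(a)}_j\hat e^{(a)}_j ,
$$
which forces $\hat e^{(a)}_k=0$ for large $k$. Hence $\inf\hat e>0$.

Let $x$ be a supersolution such that $\hat x$ has a negative entry, and put
$c=\sup(-\hat x/\hat e)>0$. Then $x+ce$ is a supersolution and
$\inf(\hat x+c\hat e)=0$. By the first part $x=-ce$, and so $(1+\La G)e=0$.
This applies to $x$ or to $-x$ for every non-zero real $x$ in the kernel.
The lemma follows.
\end{proof}

\begin{proposition}\label{pr:fold}
{\rm (1)} The solution $s(\omega)$ and the function $\Delta_\kappa$ continue
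analytically along the path $\omega(t\rho)$, $0\le t<1$.

{\rm (2)} There is an analytic function $\xi$ near $\bar\omega$ in $X$, with
$\xi(\bar\omega)=0$ and with differential
$-\sum_\tau\bar m_\tau\,d\omega_\tau/\bar\omega_\tau$ at $\bar\omega$, such that
near the end of the path
$$
s=s_0(\omega)+\xi^{1/2}s_1(\omega),\qquad
\Delta_\kappa=a_\kappa(\omega)\xi^{-1/2}+b_\kappa(\omega).
$$
Here $s_0,s_1,a_\kappa,b_\kappa$ are analytic near $\bar\omega$, and
$s_0(\bar\omega)=\bar s$, $s_1(\bar\omega)=-\sqrt{2/\Sigma}\,\bar m$,
$a_\kappa(\bar\omega)\ne0$.

{\rm (3)} Let $y$ move through $\rho$ with non-zero velocity along a smooth real
curve on which $\xi(\omega(y))=0$. Then the second derivative of
$\sum_au_a\log y_a$ at $\rho$ is negative.
\end{proposition}

\begin{proof}
(1) Let $s,s'$ be real solutions at $\omega(t\rho),\omega(t'\rho)$, where
$0<t\le t'$, and put $x=s'-s$. By convexity of the exponential,
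$$
1=(1-v)e^{-x}+v\,(t'/t)^ke^{-Gx}\ \ge\ 1-(1-v)x-v\,Gx .
$$
So $x$ is a supersolution for $\La(s)$. If $t<t'$, it is not in the kernel.

Let $T$ be the set of $t\in[0,1)$ for which there is a real solution $s\in X$ at
$\omega(t\rho)$ with $\hat s\le\hat{\bar s}$. It contains $0$. Such a solution
is non-negative by (\ref{eq:Q}), so $Gs$ is uniformly bounded and
$s_\tau=O(\rho_a^k)$ uniformly. These solutions thus lie in a compact subset of
$X$, and $T$ is closed in $[0,1)$.

For $0<t\in T$ apply {\sc Lemma} \ref{lem:max} with $e=\bar s-s$. We find that
$\inf(\hat{\bar s}-\hat s)>0$ and that $1+\La G$ is invertible. Both facts are
obvious for $t=0$. By the implicit function theorem $T$ is open, so $T=[0,1)$.
If $s,s'$ are two such solutions for the same $t$, the lemma gives
$\hat s'\ge\hat s$ and $\hat s\ge\hat s'$. So the solution is unique, and it is
the required continuation.

(2) By (\ref{eq:crit}) and {\sc Lemma} \ref{lem:max}, the kernel of
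$1+\bar\La G$ is $\C\bar m$. Its range is the annihilator of $\bar p$, because
$\bar p\cdot\bar\La Gx=\bar m\cdot Gx=-\bar p\cdot x$.
Note that $\bar p\cdot\bar m>0$. Put
$$
\Psi=e^{\bar s}(1-e^{-s}-\omega e^{-Gs}),\qquad
s=\bar s+z\bar m+s',\qquad \bar p\cdot s'=0 .
$$
The condition $\Psi\in\C\bar m$ determines $s'$ as an analytic function of
$(z,\omega)$, with $s'=O(|z|^2+\|\omega-\bar\omega\|)$.
The remaining equation is
$$
0=\bar p\cdot\Psi=-\frac{\Sigma}{2}z^2
-\sum_\tau\bar m_\tau\frac{\omega_\tau-\bar\omega_\tau}{\bar\omega_\tau}+\cdots,
$$
where the omitted terms are
$O(|z|^3+|z|\,\|\omega-\bar\omega\|+\|\omega-\bar\omega\|^2)$.
By Weierstrass preparation its two small roots are
$z=z_0(\omega)\mp\sqrt{2\xi(\omega)/\Sigma}$, with $z_0$ analytic,
$z_0(\bar\omega)=0$, and $\xi$ as stated. On the path,
$\xi=1-t+O((1-t)^2)$. Since $\inf\hat{\bar m}>0$, the smaller root gives
$\hat s\le\hat{\bar s}$ for $t$ near $1$. It is therefore the solution found
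in (1).

Write $\det(1+\La G)=d_0(\omega)+\xi^{1/2}d_1(\omega)$. On $\xi=0$ the root is
double, so the linearization has a kernel and $d_0=0$. Thus $\xi$ divides
$d_0$. The eigenvalue $0$ of $1+\bar\La G$ is algebraically simple, and its
derivative along $s=\bar s+z\bar m$ is
$$
\frac{\bar p\cdot(1+\bar\La)\bar m\,G\bar m}{\bar p\cdot\bar m}
=-\frac{\Sigma}{\bar p\cdot\bar m}\ne0 .
$$
Hence $d_1(\bar\omega)\ne0$, and (\ref{eq:Delta}) gives the assertion on
$\Delta_\kappa$.

(3) On the curve, $s=s_0(\omega(y))$ solves
$\log(1-e^{-s_\tau})+(Gs)_\tau=k\log y_a$. Differentiating once shows that
$\dot s\ne0$ and $\dot s_\tau=O(k\bar\La_\tau)$. Differentiate twice, multiply
by $\bar m_\tau$ and sum. The terms with $\ddot s$ cancel by (\ref{eq:crit}),
and what remains is
$$
\sum_au_a(\log y_a)''
=-\sum_\tau\bar m_\tau\frac{1+\bar\La_\tau}{\bar\La_\tau^2}\,\dot s_\tau^2<0 .\qedhere
$$
\end{proof}

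\section{Limit shape for wild quivers}

\subsection{Main theorem}
When $A_d\ne0$, let ${\sf X}_d$ be the random variable which takes the value
$i$ with probability $a_{d,i}/A_d(1)$.

\begin{theorem}\label{th:main}
Take a connected quiver with $n$ vertices and a direction $u$ satisfying
{\rm (\ref{eq:u})}. Let $\rho$ and $\Sigma$ be given by {\sc Proposition}
{\rm \ref{pr:crit}} and {\rm (\ref{eq:Sigma})}. Let $d$ tend to infinity in such
a way that $d=Lu+o(\sqrt L)$, where $L=|d|$. Then:

{\rm (1)} There is a constant $c>0$, depending only on the quiver and on $u$,
such that
$$
A_d(1)\sim c\,L^{-(n+4)/2}\rho^{-d}.
$$

{\rm (2)} ${\sf X}_d/\sqrt{\Sigma L^3}$ converges to the Brownian excursion area
${\mathcal B}$, in distribution and with all moments.
\end{theorem}

We make a few remarks before giving the proof.

\begin{remark}
By the Perron--Frobenius theorem, a direction satisfying (\ref{eq:u}) exists
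exactly when the spectral radius of $(I_{ab})$ exceeds $2$, that is, when the
quiver is wild. Kac polynomials of imaginary roots are invariant under the Weyl
group generated by the reflections at the vertices without loops \cite{Ka}.
So the theorem also describes all Weyl images of such directions. We call these
directions {\em regular}. They form an open dense subset of the imaginary cone.
For the $g$-loop quiver with $g\ge2$, the theorem applies to the whole
sequence $A_L$.
\end{remark}

\begin{remark}
For an indivisible $d$ and a quiver without loops, $a_{d,i}$ is the Betti
number of degree $2(e-i)$ of a smooth quiver variety of complex dimension $2e$,
where $e=1-\frac12\sum C_{ab}d_ad_b$ \cite{CV}. Thus almost all of the
cohomology lies below the middle degree at a distance of order $L^{3/2}$, and
the mean distance is asymptotic to $\sqrt{\pi\Sigma L^3/2}$.
\end{remark}

\begin{remark}
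The theorem says nothing about directions on a reflecting hyperplane, and we do
not prove a local limit theorem for the individual coefficients $a_{d,i}$.
The moduli spaces of Higgs bundles, which also appear in \cite{HR}, are not
treated here.
\end{remark}

\subsection{Proof of {\sc Theorem} \ref{th:main}}

Put $q=e^\eps$ and expand
$$
N_\kappa=\sum_{j\ge0}\eps^{2j}N_{\kappa,j}(y).
$$
By {\sc Theorem} \ref{th:MN}, each $N_{\kappa,j}$ has non-negative coefficients.
Let ${\mathbb D}$ be the polydisc $|y_a|<\rho_a$, and put $\beta=\sqrt{\Sigma/2}$.

\subsubsection{Singularity at $\rho$}
We write $\xi$ for $\xi(\omega(y))$, and use the coordinates
$$
y_a=\rho_a\,x\,e^{i\theta_a},\qquad |x|<1,\quad \theta_a\in\R,\quad\theta_n=0 .
$$
At $\rho$ we have $y_a\partial\xi/\partial y_a=-u_a$. So near $(x,\theta)=(1,0)$
the function $\xi$ is $1-x/x(\theta)$ times an analytic function with value $1$
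at that point. By {\sc Proposition} \ref{pr:fold} (3), applied with real
parameters $\vartheta_a=i\theta_a$,
\begin{equation}\label{eq:xtheta}
\log x(\theta)=-i\sum_au_a\theta_a+\frac12{\mathcal Q}(\theta)+O(|\theta|^3),
\end{equation}
where ${\mathcal Q}$ is a positive definite quadratic form in
$\theta_1,\ldots,\theta_{n-1}$. In particular $|x(\theta)|\ge1$ for small real
$\theta$, so the principal value of $\xi^{1/2}$ is defined for $|x|<1$.

We say that a function has {\em leading term} $c\,\xi^{-\alpha}$ if, for
$(x,\theta)$ near $(1,0)$ and $|x|<1$, it equals
$\xi^{-\alpha}\varphi(\xi^{1/2},y)$ with $\varphi$ analytic at $(0,\rho)$ and
$\varphi(0,\rho)=c$.

\begin{proposition}\label{pr:major}
The series $N_{\kappa,j}$ converges in ${\mathbb D}$ and has leading term
$a_\kappa(\bar\omega)\,\beta^{2j}U_j\,\xi^{-3j-1/2}$.
\end{proposition}

\begin{proof}
Let $\log\frac{\sinh(z/2)}{z/2}=\sum_{j\ge1}c_jz^{2j}$, so $c_1=\frac1{24}$.
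Whatever the signs of the $p_\tau$,
$$
\prod_\tau\qb{p_\tau+m_\tau}{m_\tau}
=\prod_\tau\binom{p_\tau+m_\tau}{m_\tau}\cdot\exp\sum_{j\ge1}\eps^{2j}\pi_j(m),
$$
$$
\pi_j(m)=c_j\sum_\tau\sum_{i=1}^{m_\tau}\bigl((p_\tau+i)^{2j}-i^{2j}\bigr).
$$
Here $\pi_j$ is a polynomial in $m$ of degree at most $2j+1$, and
$\pi_1=\frac1{24}\sum_\tau m_\tau p_\tau(m_\tau+p_\tau+1)$.
The term indexed by $\tau$ is divisible by $m_\tau$. So the coefficient of a
monomial in $\pi_j$ grows at most polynomially in the indices $k$ of its
variables.

Let $\Pi_j(m)$ be the coefficient of $\eps^{2j}$ in the exponential. It has
degree at most $3j$, and its part of degree $3j$ takes the value
$(\Sigma/24)^j/j!$ at $m=\bar m$. With
$D_\tau=\omega_\tau\partial/\partial\omega_\tau$ we have the identity of formal
series
\begin{equation}\label{eq:NPi}
N_{\kappa,j}(y)=\bigl(\Pi_j(D)\Delta_\kappa\bigr)(\omega(y)).
\end{equation}

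Suppose that $|y_a|\le R'<R$. At $\omega(y)$ the vector field $D_\tau$ has norm
at most $(R'/R)^k$. Apply a monomial in the $D_\tau$ of bounded degree to a
function which is bounded and analytic on a ball around $\omega(y)$. By Cauchy's
inequalities the result is $O(\prod(R'/R)^k)$, the product being taken over the
distinct indices in the monomial. Hence the right side of (\ref{eq:NPi})
converges locally uniformly near each point $t\rho$, $0\le t<1$, and continues
$N_{\kappa,j}$ analytically along this segment. By Pringsheim's theorem
$N_{\kappa,j}$ converges in ${\mathbb D}$.

Near $\rho$ insert $\Delta_\kappa=a_\kappa\xi^{-1/2}+b_\kappa$, and apply the
same estimate to the derivatives of $a_\kappa$, $b_\kappa$ and $\xi$.
The most singular term arises when all of $3j$ derivatives fall on the power
of $\xi$. Since $D_\tau\xi=-\bar m_\tau$ at $\bar\omega$, that term is
$$
a_\kappa(\bar\omega)\,\frac{(\Sigma/24)^j}{j!}
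\Bigl(-\frac{d}{d\xi}\Bigr)^{3j}\xi^{-1/2},
$$
and $\Sigma/24=\beta^2/12$.
\end{proof}

\subsubsection{Regularity away from $\rho$}
Call a function on ${\mathbb D}$ {\em smooth off $\rho$} if, for each $\delta>0$,
all its derivatives with respect to the operators $y_a\partial/\partial y_a$ are
bounded on the set
\begin{equation}\label{eq:minor}
y_a=t\rho_ae^{i\theta_a},\qquad 0\le t<1,\qquad\max_a|1-e^{i\theta_a}|\ge\delta .
\end{equation}
In this definition all $n$ angles are free. The next proposition is where the
positivity of $M_\kappa$ is essential.

\begin{proposition}\label{pr:minor}
Each $N_{\kappa,j}$ is smooth off $\rho$.
\end{proposition}

\begin{proof}
Write $L=|\wt m|$. By {\sc Theorem} \ref{th:MN}, each of the derivatives in
question is a sum over admissible $m$ of the form
$\sum_mf(m)e^{i\theta\cdot\wt m}$, where
$$
f(m)=t^L\,\Pi(m)\,w(m),\qquad
w(m)=\rho^{\wt m}\prod_\tau\binom{p_\tau+m_\tau}{m_\tau},
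$$
and $\Pi$ is a polynomial of size $L^{O(1)}$. Set $f=0$ on all other integer
sequences. Choose $a$ with $|1-e^{i\theta_a}|\ge\delta$, and let $\nabla$ be the
backward difference in the variable $m^{(a)}_1$. Then
$$
(1-e^{i\theta_a})^r\sum_mf(m)e^{i\theta\cdot\wt m}
=\sum_m(\nabla^rf)(m)\,e^{i\theta\cdot\wt m}.
$$
So it suffices to bound $\sum_m|\nabla^rf(m)|$, uniformly in $0<t<1$, for
one large $r$.

Call an admissible $m$ {\em typical} if $w(m)\ge\exp(-L^{0.6})$. There are only
$e^{O(\sqrt L)}$ configurations of size $L$. Hence the differences that involve
no typical configuration have a bounded sum. Also, {\sc Proposition}
\ref{pr:major} at $y=(1-1/L)\rho$ shows that the sum of $w(m)$ over the
admissible $m$ of size $L$ is $O(\sqrt L)$. It is therefore enough to prove
that an $r$-th difference involving a typical $m$ is $O(L^{O(1)-r/10}w(m))$,
where the exponent $O(1)$ does not depend on $r$.

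We first locate the typical configurations. By (\ref{eq:Q}) and (\ref{eq:p}),
$$
w(m)=e^{\gamma\cdot\bar s}\prod_\tau b_\tau,\qquad
b_\tau=\binom{p_\tau+m_\tau}{m_\tau}\bar v_\tau^{m_\tau}(1-\bar v_\tau)^{p_\tau}.
$$
Each $b_\tau$ is a binomial probability. Dropping the index $\tau$, we have
\begin{equation}\label{eq:b}
b\le\exp\Bigl(-(1-\bar v)\bigl(\sqrt m-\sqrt{\bar\La p}\,\bigr)^2\Bigr),\qquad
b\le\bar v^{m/2}e^{(p+m)\sqrt{\bar v}} .
\end{equation}
The second bound follows from the binomial theorem. For the first, put
$v'=m/(p+m)$. Then $b\le(\bar v/v')^m((1-\bar v)/(1-v'))^p$, and by the inequality
of the means this is at most
$$
\Bigl(\sqrt{\bar vv'}+\sqrt{(1-\bar v)(1-v')}\Bigr)^{2(p+m)}
=\Bigl(1-\frac{(1-\bar v)(\sqrt m-\sqrt{\bar\La p}\,)^2}{p+m}\Bigr)^{p+m}.
$$

Let $m$ be typical. Note that $0\le p_\tau\le\kappa k+O(L)$. The first bound in
(\ref{eq:b}) and the Cauchy--Schwarz inequality give
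\begin{equation}\label{eq:close}
\sum_\tau|m_\tau-\bar\La_\tau p_\tau|=O(L^{0.8}).
\end{equation}
The second bound, used for $k>(\log L)^2$, shows that the sum of $km_\tau$ over
these $k$ is $O(L^{0.6})$. With the norm $\|x\|_1=\sum_\tau k|x_\tau|$ we obtain
$$
\|(1+\bar\La G)m\|_1=\|m-\bar\La p+\bar\La\gamma\|_1=O(L^{0.9}).
$$
The operator $\bar\La G$ is compact for this norm as well, and the kernel of
$1+\bar\La G$ is still $\C\bar m$. Since $\|m\|_1=L$ and $\|\bar m\|_1=1$, it
follows that $\|m-L\bar m\|_1=O(L^{0.9})$. For large $L$, therefore, $m^{(a)}_1$
and all the $p_\tau$ are at least $cL$, with $c>0$ fixed. Now (\ref{eq:close})
gives $\sum_\tau|m_\tau/p_\tau-\bar\La_\tau|=O(L^{-0.2})$.

Replace $m^{(a)}_1$ by $m^{(a)}_1+z$, where $z\in\C$ and $|z|\le L^{0.1}$.
This changes $p^{(b)}_k$ by $-C_{ba}z$, so the integer points of the disc are
admissible. Interpret the binomial coefficients by gamma functions. By
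Stirling's formula and the last estimate, on this disc
$$
\frac{d}{dz}\log w=\log\rho_a-\log\bar v^{(a)}_1-(G\bar s)^{(a)}_1+O(L^{-0.2})
=O(L^{-0.2}).
$$
The second equality is the $Q$-system (\ref{eq:Q}). So $f$ is analytic in $z$
and is $O(L^{O(1)}w(m))$ on the disc. Cauchy's inequalities give the required
bound on its $r$-th differences.
\end{proof}

Let $F_{\kappa,j}(y)$ be the coefficient of $\eps^{2j}$ in $\log N_\kappa$.
By {\sc Proposition} \ref{pr:exp} and {\sc Theorem} \ref{th:known} (1), its
coefficients are non-negative. They are therefore bounded by those of
$N_{\kappa,j}$, and $F_{\kappa,j}$ converges in ${\mathbb D}$.

\begin{lemma}\label{lem:log}
Each $F_{\kappa,j}$ is smooth off $\rho$.
\end{lemma}

\begin{proof}
Since $F_{\kappa,0}=\log N_{\kappa,0}$ has non-negative coefficients, on the set
(\ref{eq:minor}) we have
$$
|N_{\kappa,0}(y)|\ge1/N_{\kappa,0}(t\rho)\ge c\sqrt{1-t}
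$$
with $c>0$. By {\sc Proposition} \ref{pr:minor}, $N_{\kappa,0}$ extends to $t=1$
as a Lipschitz function. A zero there would make it $O(1-t)$ along a radius,
contradicting the lower bound. So $N_{\kappa,0}$ is bounded away from zero on
(\ref{eq:minor}), and the lemma follows from {\sc Proposition} \ref{pr:minor}.
\end{proof}

\subsubsection{Extraction of coefficients}
The next lemma combines Darboux's method with the usual proof of a local limit
theorem (cf. \cite{FS}).

\begin{lemma}\label{lem:transfer}
Let $F=\sum F_dy^d$ converge in ${\mathbb D}$, be smooth off $\rho$, and have
leading term $c\,\xi^{-\alpha}$ with $\alpha>0$. Then for $d$ as in
{\sc Theorem} {\rm \ref{th:main}},
$$
F_d=\Bigl(\frac{c}{\Gamma(\alpha)}+o(1)\Bigr)L^{\alpha-1}\,{\mathcal G}_d,\qquad
{\mathcal G}_d=\frac{\rho^{-d}}{\sqrt{(2\pi L)^{n-1}\det{\mathcal Q}}} .
$$
\end{lemma}

\begin{proof}
Let $f_L(\theta)$ be the coefficient of $x^L$ in $F$. Fix a large $r$.
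For $\theta$ outside a small neighbourhood of $0$, the function $F$ has $r$
bounded derivatives in $x$ on the unit disc, so $f_L(\theta)=O(L^{-r})$.
For $\theta$ inside it, the same holds after subtracting from $F$ finitely many
terms $c_j(\theta)(1-x/x(\theta))^{-\alpha+j/2}$, where $c_0(0)=c$. Hence,
uniformly in such $\theta$,
$$
f_L(\theta)=x(\theta)^{-L}L^{\alpha-1}
\Bigl(\frac{c_0(\theta)}{\Gamma(\alpha)}+O(L^{-1/2})\Bigr)+O(L^{-r}).
$$
Now $\rho^dF_d$ is the mean of $f_L(\theta)e^{-i\theta\cdot d}$ over the
$(n-1)$-dimensional torus. Put $\theta=\theta'/\sqrt L$, and use
(\ref{eq:xtheta}), $d=Lu+o(\sqrt L)$ and dominated convergence.
\end{proof}

\subsubsection{Moments}
We have $\log N_\kappa=\sum_{e\ge1}B_\kappa(y^e,q^e)/e$. In each order in $\eps$,
the terms with $e\ge2$ converge in the larger polydisc $|y_a|<\rho_a^{1/2}$.
They affect neither the leading terms below nor smoothness off $\rho$.
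Put ${\mathcal E}=\sum_ay_a\partial/\partial y_a$, so that ${\mathcal E}\xi=-1$
at $\rho$.

At $q=1$ we have $B_2-B_1=\sum_d|d|A_d(1)y^d$. By (\ref{eq:Delta}),
$F_{2,0}-F_{1,0}=\sum_\tau ks_\tau$. By {\sc Proposition} \ref{pr:fold} (2) and
$|\wt\bar m|=1$, the series ${\mathcal E}(B_2-B_1)$ therefore has leading term
$(2\beta)^{-1}\xi^{-1/2}$. {\sc Lemmas} \ref{lem:log} and \ref{lem:transfer} give
\begin{equation}\label{eq:total}
A_d(1)\sim\frac{L^{-5/2}}{2\sqrt\pi\,\beta}\,{\mathcal G}_d .
\end{equation}
This proves (1).

For (2), put ${\sf Y}_d={\sf X}_d+(|d|-1)/2$. From the definition of $B_1$,
$$
\frac{2\sinh(\eps/2)}{\eps}\,B_1(y,e^\eps)
=\sum_{r\ {\rm odd}}\eps^{r-1}\,\frac{2}{r!}\sum_dA_d(1)\,
{\mathbb E}({\sf Y}_d^r)\,y^d .
$$
Apply ${\mathcal E}$ to both sides. By {\sc Proposition} \ref{pr:major}, the
leading term of the coefficient of $\eps^{r-1}$ is the same as in
$$
-\frac{d}{d\xi}\log\sum_{j\ge0}(\beta\eps)^{2j}U_j\,\xi^{-3j-1/2}.
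$$
The factor $2\sinh(\eps/2)/\eps$ contributes only less singular terms.
By {\sc Lemma} \ref{lem:U}, this leading term is
$4K_r\beta^{r-1}\xi^{(1-3r)/2}$. So {\sc Lemmas} \ref{lem:log} and
\ref{lem:transfer} give
$$
\frac{2L}{r!}\,A_d(1)\,{\mathbb E}({\sf Y}_d^r)
\sim\frac{4K_r\beta^{r-1}}{\Gamma((3r-1)/2)}\,L^{(3r-3)/2}\,{\mathcal G}_d .
$$
Dividing by (\ref{eq:total}) and comparing with (\ref{eq:airy}), we obtain
$$
{\mathbb E}\Bigl({\sf Y}_d/\sqrt{\Sigma L^3}\Bigr)^r\longrightarrow
{\mathbb E}\,{\mathcal B}^r\qquad(r\ \text{odd}).
$$

The variables ${\sf Y}_d/\sqrt{\Sigma L^3}$ are non-negative, so all their
moments are bounded. Let $\mu$ be any limit point of their laws. It has the same
odd moments as ${\mathcal B}$. Hence the symmetrization on $\R$ of the finite
measure $x\,d\mu(x)$ has the same moments as the corresponding measure for
${\mathcal B}$. The latter has exponential moments and is determined by its
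moments. So $\mu$ agrees with the law of ${\mathcal B}$ on $(0,\infty)$.
This set has mass one for ${\mathcal B}$, hence the two laws coincide.

Convergence in distribution follows, and the bounds on the moments give
convergence of all moments. Finally ${\sf Y}_d-{\sf X}_d=O(L)$ is negligible
on the scale $L^{3/2}$. This completes the proof of {\sc Theorem} \ref{th:main}.

\appendix
\section{Examples of fermionic forms}\label{app:ex}

We take $\kappa=1$ and describe $m^{(a)}$ by the partition having $m^{(a)}_k$
parts equal to $k$.

For the quiver with two loops, every configuration is admissible. The
partitions $(1,1)$ and $(2)$ contribute $\qb{7}{2}=[11]+[7]+[3]$ and $[7]$ to
the coefficient of $y^2$ in $M_1$. From $A_1=q^2$ and $A_2=q^5+q^3$ we get
$$
B_1=[4]\,y+([11]+[7])\,y^2+\cdots .
$$
The symmetric square of $[4]$ is $[7]+[3]$, in agreement with
{\sc Proposition} \ref{pr:exp}.

Next take two vertices joined by three arrows, and let the partition at the
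second vertex be $(1)$. The table lists the contributions to $N_1$ according to
the partition at the first vertex.
\begin{center}
\begin{tabular}{c|c|c|c}
$d$ & partition & admissible & contribution\\ \hline
$(2,1)$ & $(1,1)$ & yes & $[6]$\\
        & $(2)$ & yes & $[2][3]$\\ \hline
$(4,1)$ & $(2,2)$ & no & $[6]$\\
        & $(3,1)$ & no & $-[6]$\\
        & $(1^4),\ (2,1,1),\ (4)$ & no & $0$
\end{tabular}
\end{center}
For $d=(2,1)$ the total is $[2]+[4]+[6]$, which matches $A_d=1+q+q^2$.
For $d=(4,1)$ the five configurations form one class in the proof of
{\sc Theorem} \ref{th:MN}, with $l=4$. Their contributions cancel, and
indeed $A_d=0$.

\end{document}
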